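\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\def\calA{\mathcal{A}}
\def\calG{\mathcal{G}}
\def\calI{\mathcal{I}}
\def\calJ{\mathcal{J}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}
\def\calR{\mathcal{R}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\bfe{\mathbf{e}}
\def\bfL{\mathbf{L}}
\def\bfR{\mathbf{R}}
\def\gothe{\mathfrak{e}}
\def\e{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
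\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\df}{df}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Iw}{\mathrm{Iw}}

\begin{document}
\title{Exact Slopes of $\mathcal{L}$-Invariants for Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p\geq5$ be a prime, $N$ an integer prime to $p$, and $k\geq 4$ an even integer. We study the $p$-adic valuations of $\calL_f-h_k$, where $f$ runs over the $p$-newforms of weight $k$, level $\Gamma_0(Np)$, given sign and given residual representation $\bar r$, and $h_k$ is an explicit multiple of a harmonic number. (1) If $\bar r$ is reducible at $p$, generic or not, we give a closed formula for these valuations and their multiplicities. (2) The $O(\log k)$ exceptional forms in a theorem of An disappear: a bounded number remain for one inertial type, and none otherwise. (3) If $\bar r$ is irreducible at $p$, the same counting formula holds at all breaks outside two residue classes modulo $p+1$.
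\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Fix a prime $p\geq5$, an integer $N\geq1$ prime to $p$, and an even weight $k\geq4$. Put $c=\frac{k-2}{2}$. A $p$-newform $f\in S_k(\Gamma_0(Np))$ has $a_p(f)=\e p^{c}$, and we call $\e=\pm1$ its \emph{sign}. Its $\calL$-invariant is normalized by the formula $\calL_f=-2a_p'(k)/a_p(k)$. Forms are counted with the multiplicity of their eigensystem in $S_k(\Gamma_0(Np))$. In this paper, we count exactly the forms whose $\calL$-invariant lies at a given distance from an explicit rational number (Theorem~\ref{main}).

\subsection{The distribution conjecture}
Bergdall and Pollack \cite{BP2} conjectured that the numbers $\frac{2(p+1)}{(p-1)k}v_p(\calL_f^{-1})$ become equidistributed on $[0,1]$, even after fixing the sign and the residual representation $\bar r$. They also asked for an explanation of the horizontal bands of repeated slopes in their data.

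An \cite{An} proved the conjecture, without the sign, when $p\geq11$ and $\bar r$ is irreducible, locally reducible and very generic. He deduced it from a finer result. Using the ghost theorem of Liu--Truong--Xiao--Zhao \cite{LTXZ1,LTXZ2}, he computed the slopes $v_p(\calL_f)$ and proved their integrality, with $O(\log k)$ exceptions. Bergdall and Pollack \cite{BP3} have since treated collections of residual representations, again for slopes below a threshold. Wang \cite{Wa} has extended the ghost theorem beyond the generic case. Conti and Gr\"af \cite{CoG} conjecture that forms with large $\calL$-invariant come in pairs of opposite sign.

We show that the exceptions come from measuring $\calL_f$ from the origin. For $k\leq p+1$, Chitrao and Ghate \cite{CG} found that the reduction of a semi-stable representation is governed by the distance from $\calL$ to a harmonic sum. Our translate plays this role for modular forms of any weight.

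\subsection{Main results}
Put
\[
h_k=\frac{2(p+1)}{p-1}\Big(1+\frac12+\dots+\frac1c\Big),
\]
and for $1\leq y\leq c$ put
\begin{equation}\label{deltaprime}
\delta'_y=c-y+v_p\left(\frac{(k-1-y)!}{(y-1)!\,\big(p\lfloor\frac{k-2y}{p+1}\rfloor\big)!\,\big(p\lfloor\frac{k-2-2y}{p+1}\rfloor\big)!}\right).
\end{equation}
Let $\delta_1\geq\dots\geq\delta_c$ be the slopes of the least concave majorant of the points $(y,\delta'_1+\dots+\delta'_y)$, $0\leq y\leq c$, and set $\delta_0=+\infty$. We will see that $\delta_1,\dots,\delta_c$ are integers and that $\delta_{c-1}>\delta_c=v_p(k(k-2))$.

Let $\bar r:\Gal(\bar\QQ/\QQ)\to\GL_2(\bar\FF_p)$ be semisimple, possibly reducible. Write
\[
k_y=k+(p-1)y,\qquad d_{\bar r}(y)=\dim S_{k_y}(\Gamma_0(N))_{\bar r}.
\]

\begin{theorem}[Slope formula]\label{main}
Fix a sign $\e$, and let $0\leq y<c$ satisfy $\delta_y>\delta_{y+1}$. Assume that
\begin{equation}\label{hyp}
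\bar r|_{I_{\QQ_p}}\not\simeq\omega_2^{k_y-1}\oplus\omega_2^{p(k_y-1)}.
\end{equation}
Among the $p$-newforms of sign $\e$ in $S_k(\Gamma_0(Np))_{\bar r}$, exactly $d_{\bar r}(y)-d_{\bar r}(0)$ satisfy $v_p(\calL_f-h_k)\leq-\delta_y$. All the others satisfy $v_p(\calL_f-h_k)\geq-\delta_{y+1}$.
\end{theorem}

Since $k_y-1$ is odd, \eqref{hyp} holds for every $y$ if $\bar r$ is reducible at $p$.

\begin{corollary}[The locally reducible case]\label{reducible}
Assume that $\bar r|_{\Gal(\bar\QQ_p/\QQ_p)}$ is reducible, and consider the $p$-newforms of sign $\e$ in $S_k(\Gamma_0(Np))_{\bar r}$.
\begin{enumerate}
\item Let $\delta>\delta_c$, and suppose that $\delta_y=\delta$ exactly for $y_1<y\leq y_2$. Then $v_p(\calL_f-h_k)=-\delta$ for exactly $d_{\bar r}(y_2)-d_{\bar r}(y_1)$ forms.
\item No other forms exist unless $(\bar r|_{I_{\QQ_p}})^{\mathrm{ss}}\simeq\omega^{c+1}\oplus\omega^{c}$. In that case the other forms satisfy $v_p(\calL_f-h_k)\geq-\delta_c$, and their number is bounded independently of $k$.
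\item If $-v_p(h_k)$ exceeds $\delta_c$ and is not one of the $\delta_y$, then every $\calL_f$ is non-zero, and its slope is the integer $\min\{v_p(h_k),v_p(\calL_f-h_k)\}$.
\end{enumerate}
\end{corollary}

The inertial type in (2) is not very generic. So under the hypotheses of \cite{An}, part (1) accounts for every form. It also explains the horizontal bands: all forms with $\delta<-v_p(h_k)$ have the same slope $v_p(\calL_f)=v_p(h_k)$.

\begin{example}
Let $p=7$ and $k=24$. Then $(\delta_1,\dots,\delta_{11})=(9,8,6,6,6,5,4,3,3,1,0)$. In the running example of \cite{An}, the function $d_{\bar r}$ increases by one at $y=2,6,10$. So $\calL_f-h_{24}$ has slopes $-8,-5,-1$ for each sign. Compare \cite[\S6]{An}, where the slopes $-8,-8,-5,-5$ are found and two are left open.

Let $p=5$ and $k=256$. Then $\delta_{127}=0$, $\delta_{126}=1$, $\delta_{125}=5$ and $v_5(h_k)=-3$. So part (3) applies, in every tame level.
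\end{example}

Theorem~\ref{main} also contains the equidistribution theorem of \cite{An}, in the following form.

\begin{corollary}[Equidistribution]\label{equi}
Fix any $\bar r$ and any sign. Let $k\to\infty$ in a class modulo $p-1$ in which $\dim S_k(\Gamma_0(N))_{\bar r}$ is unbounded. Then the numbers $\frac{2(p+1)}{(p-1)k}v_p(\calL_f^{-1})$ are equidistributed on $[0,1]$, with discrepancy $O(\log k/k)$.
\end{corollary}

\begin{remark}
We do not treat $p=2,3$. We do not locate the slopes inside the gaps excluded by \eqref{hyp}, nor those of the extra forms in Corollary~\ref{reducible}(2). When $v_p(\calL_f-h_k)=v_p(h_k)$, we obtain only a lower bound for $v_p(\calL_f)$ itself.
\end{remark}

\subsection{Main inputs}
We use the Greenberg--Stevens formula and the theorems of Deligne and Fontaine on forms of small weight; both are stated in \S\ref{secglobal}. We do not use the ghost theorem, but we borrow several ideas from its circle. Our polynomials $g_m$ are ghost polynomials in the sense of \cite{BP1}. The corank argument that produces their zeros is from \cite{LTXZ2}. The spans of \S\ref{secgame} are a version of the near-Steinberg ranges of \cite{LTXZ1}. Lemma~\ref{halo} is a variant of the halo estimate of \cite{LWX}. To include reducible $\bar r$ we use partial modular symbols \cite{BD}, which are applied to slope estimates in \cite{Div}. As in \cite{An} and \cite{ABGT}, we study all the $\calL$-invariants of one weight at once by differentiating in the weight.

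\subsection{Overview of the proof}
We factor $U_p=\phi J$, where $\phi$ is an isometry and $J$ depends only on $p$ and the weight. A non-split torus cuts $J$ into $p+1$ matrices. In \S\ref{secJ} we show that their leading principal minors are ghost polynomials times units. In \S\ref{secgame} we organize the valuations of these polynomials by a game with chips. In \S\ref{secest} we prove that Gaussian elimination on $J$, along the blocks given by the game, has integral triangular factors. In \S\ref{secder} we deduce which directions the derivative of $J$ expands by more than a given factor. The number $h_k$ appears there through the logarithmic derivative of the middle pivot. In \S\ref{secglobal} we bring back $\phi$. The count then needs one transversality condition, which is the invertibility of $T_p$ modulo $p$ in a single Serre weight.

\subsection*{Notations and normalizations}
We normalize $v_p(p)=1$. Coefficients lie in a sufficiently large finite extension of $\QQ_{p^2}(\sqrt p)$, with ring of integers $\calO$. A bar denotes reduction of a unit ball modulo the maximal ideal. We write $\omega$ for both the Teichm\"uller and the mod $p$ cyclotomic character, and $\omega_2$ for a fundamental character of level two. Put
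\[
n=k-2=2c,\qquad n_u=n+(p-1)u,\qquad c_u=n_u/2\qquad(u\in\ZZ).
\]
For an integer $e\geq0$, let $\nu_e$ and $|\cdot|_e$ be the Gauss valuation and norm of the disc $v_p(s-n)\geq e$, extended to meromorphic functions of $s$. The norm of a matrix is the supremum of the norms of its entries. We often use that a function with no pole in a residue disc is bounded there by its Gauss norm.

\section{A universal operator and its principal minors}\label{secJ}
In this section, we define $J$, compute its leading principal minors, and locate the poles that arise in Gaussian elimination.

\subsection{The operator $J$}
Let $K=\GL_2(\ZZ_p)$, and let $\Iw$ be the subgroup of matrices that are upper triangular modulo $p$. Matrices act on functions of a column vector $(X,Y)$ by $(F|g)(x)=F(gx)$. Put $\chi_s(x)=\omega(x)^n\langle x\rangle^s$. For $|s|\leq1$, let $\calA$ and $\calA'$ be the Banach spaces of functions on $\ZZ_p\times\ZZ_p^\times$ and $\ZZ_p^\times\times p\ZZ_p$ with orthonormal bases
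\[
\bfe_j=p^{j/2}\chi_s(Y)(X/Y)^j,\qquad \bfe'_j=p^{-j/2}\chi_s(X)(Y/X)^j\qquad(j\geq0).
\]
We call $j$ the \emph{degree}. The group $\Iw$ acts on both spaces by isometries that are analytic in $s$ and have diagonal reduction. The matrix $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$ sends $\bfe'_j$ to $\bfe_j$.

Let $\calI=\bigoplus_{g}\calA|g$ and $\calI'=\bigoplus_g\calA'|g$, with $g\in\Iw\backslash K$, be the induced representations. The domains of the $p+1$ summands of $\calI'$ partition the primitive vectors. Extending each component by zero and adding defines a compact $K$-equivariant map $J=J(s):\calI\to\calI'$.

Let $s=n_u\geq0$, and let $V=V_{n_u}$ be the space of homogeneous polynomials of degree $n_u$. Each summand contains $V$, which gives subspaces $\calP\subset\calI$ and $\calP'\subset\calI'$ spanned by the degrees $\leq n_u$. Let $\pr:\calP\to V$ be the sum, $\iota:V\to\calP'$ the diagonal, and $W:\calP\to\calP'$ the identity on each summand. Then
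\begin{equation}\label{classical}
J(n_u)|_{\calP}=\iota\circ\pr-W,\qquad W\bfe_j=p^{c_u}\bfe'_{n_u-j}.
\end{equation}

\subsection{Decomposition under a non-split torus}
Fix a non-square $\xi\in\ZZ_p^\times$. Let $\TT\simeq\mu_{p^2-1}$ be the group of torsion elements $\left(\begin{smallmatrix}\alpha&\xi\beta\\ \beta&\alpha\end{smallmatrix}\right)\in K$. The quotient $\TT/\mu_{p-1}$ is in bijection with $\Iw\backslash K$. So $\calI$ and $\calI'$ are orthogonal sums of eigenspaces for the $p+1$ characters $\psi$ of $\TT$ extending $\omega^n$.

Unless stated otherwise, in \S\S\ref{secJ}--\ref{secder} we work in one $\psi$-eigenspace. We write $\bfe_j$ for $\sum_{g\in\TT/\mu_{p-1}}\psi(g)^{-1}\bfe_j|g$, and likewise $\bfe'_j$. The matrix of $J$ is given by
\[
\sum_{i,j\geq0}p^{-(i+j)/2}\binom sjJ_{ij}\,z^iw^j=\sum_{1\neq g\in\TT/\mu_{p-1}}\psi(g)^{-1}\chi_s\big(\beta+\alpha(z+w)+\xi\beta zw\big).
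\]
Hence $\big(J_{ij}\binom sj\big)$ is symmetric. From the definition, $J_{ij}$ is analytic for $v_p(s)>\frac1{p-1}-1$, and
\begin{equation}\label{integral}
v_p(J_{ij}(n_u))\geq(i+j)/2.
\end{equation}

If $n_z\geq0$, the characters of $\TT$ on $V_{n_z}$ are $g^{n+(p-1)b}$ for $z\leq b\leq n+pz$. So for $\psi(g)=g^{n+(p-1)b_0}$, the $\psi$-part of $V_{n_z}$ has dimension
\[
d(z)=\Big\lfloor\frac{n+pz-b_0}{p+1}\Big\rfloor-\Big\lfloor\frac{z-1-b_0}{p+1}\Big\rfloor.
\]
We use this formula for all $z\in\ZZ$. We call $z$ a \emph{site}, $d(z)$ its \emph{position}, and $\hgt(z)=\lfloor n_z/(p+1)\rfloor$ its \emph{height}. The half-integer $x_u=\frac{k-1+(p+1)u}2=c_u+u+\frac12$ is the \emph{mirror} $u$, and the sites $x_u\pm\frac12$ \emph{flank} it. We have
\begin{equation}\label{dfacts}
d(z)\in\{\hgt(z),\hgt(z)+1\},\qquad d(z)+d(2x_u-z)=n_u+1.
\end{equation}
For the second identity, note that the two ranges of $b$ fit together modulo $p+1$ into one range of length $(p+1)(n_u+1)$. In particular $d(u)+d(k-1+pu)=n_u+1$.

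The two sites flanking $u$ have height $c_u$, and positions $c_u$ and $c_u+1$ in some order. Every other integer is the height of exactly one site. Hence $z<z'$ implies $d(z)\leq d(z')$, unless $z$ and $z'$ flank the same mirror.

\begin{lemma}\label{halo}
Let $P$ be the matrix of $J$ in the bases $\chi_s(Y)\binom{X/Y}j$ and $\chi_s(X)(Y/pX)^i/i!$. If $\frac1{p-1}<\theta\leq1$ and $v_p(s)\geq\theta-1$, then $v_p(P_{ij})\geq\theta(i-\lfloor j/p\rfloor)$.
\end{lemma}
\begin{proof}
The series $\sum a_iz^i/i!$ with $v_p(a_i)\geq\theta i$ form a ring $\mathcal B$. It contains $\ZZ_p[\![pz]\!]$ and $\chi_s(\beta+p\alpha z)$. Put $q=\lfloor j/p\rfloor$. It suffices to show that $p^{\theta q}\binom xj\in\mathcal B$ when $x=x_0+pzG(pz)$, with $x_0$ and $G$ integral. Separating $q$ factors of the numerator that are divisible by $p$, we see that $\binom xj$ is $\binom{x_1+zG(pz)}q$ times an element of $\ZZ_p[\![pz]\!]$, for some $x_1\in\ZZ_p$. Differentiation is $\log(1+\nabla)$, where $\nabla$ is the difference operator. So the $l$-th derivative of $\binom\cdot q$ at $x_1$ has valuation at least $-\frac{q-l}{p-1}\geq\theta(l-q)$ for $l\leq q$. Now apply Taylor's formula.
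\end{proof}

Let $A_m=(J_{ij})_{0\leq i,j<m}$. Writing $x^+=\max\{x,0\}$, put
\[
g_m(s)=\prod_{n_u\geq0}\big(p(s-n_u)\big)^{(\min\{m,\,n_u+1-m\}-d(u))^+},\qquad \df_m=\deg g_m-\sum_{j<m}\big(j-\lfloor j/p\rfloor\big).
\]

\begin{proposition}\label{minors}
The function $\gamma_m=\det A_m/g_m$ is analytic of absolute value $1$ on $|s|\leq1$. Moreover $\df_m\leq\frac{p-1}2$, and $\df_m=0$ if $p\mid m$.
\end{proposition}
\begin{proof}
Put $\mu=\min\{m,n_u+1-m\}$. By \eqref{classical}, $A_m(n_u)$ kills the vectors of $\ker(\pr)$ of degree $<\mu$. So its corank is at least $\mu-d(u)$, and $\gamma_m$ is a power series over $\QQ_{p^2}$. Since $\det A_m$ is also a principal minor of $P$, Lemma~\ref{halo} gives
\begin{equation}\label{gammabound}
v_p(\gamma_m(s))\geq-\theta\df_m\qquad\text{for }v_p(s)\geq\theta-1,\quad \tfrac1{p-1}<\theta<1.
\end{equation}

\emph{Step 1: $\prod_\psi\gamma_m(m-1)$ is a unit.} At $s=m-1$ we have $\chi_s(x)=x^s\omega(x)^a$ with $1\leq a\leq p-1$. On the degrees $<m$, the full operator $J$ is the identity of $V_{m-1}$ tensored with a matrix $H$ of size $p+1$. The entries of $H$ are the values $\omega(\ell(x))^a$, for linear forms $\ell$ and vectors $x$ over $\FF_p$ taken up to scalars. If $a<p-1$, then $H$ has rank $a+1$ modulo $p$, and its product with the transpose of the matrix for $\omega^{-a}$ is $p$. If $a=p-1$, then $\det H=\pm p$. In both cases $v_p(\det H)=p-a$, so
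\[
\sum_\psi v_p(\det A_m(m-1))=(p+1)\tfrac{m(m-1)}2+m(p-a)=\tfrac{p+1}2m^2+\big(\tfrac{p-1}2-a\big)m.
\]

Write $n_u=m-1+l$, so that $l\equiv a\pmod{p-1}$. By \eqref{dfacts}, $\prod_\psi g_m$ vanishes at $n_u$ to order $\min\{pm-l,pl-m\}^+$. This is zero for $l\leq0$, and for $l>0$ it equals
\[
(pm-l)^+-(p+1)(m-l)^++p(m/p-l)^+.
\]
Summing over $l>0$ in this class, put $\Sigma(x)=\sum(x-l)^+$ and $\Phi(x)=\sum(x-l)^+(1+v_p(l))$. Then $\Phi(px)=\Sigma(px)+p\Phi(x)$. Also $\Sigma(x)-\frac{x^2}{2(p-1)}-(\frac12-\frac a{p-1})x$ has period $p-1$ for $x\geq0$. Hence
\[
\sum_\psi v_p(g_m(m-1))=\Phi(pm)-(p+1)\Phi(m)+p\Phi(m/p)=\Sigma(pm)-\Sigma(m),
\]
which is again $\frac{p+1}2m^2+(\frac{p-1}2-a)m$.

\emph{Step 2: the case $p\mid m$.} Here $\sum_\psi\deg g_m=\Sigma(pm)-(p+1)\Sigma(m)+p\Sigma(m/p)=\frac{p^2-1}{2p}m^2$, so $\sum_\psi\df_m=0$. By Step 1, \eqref{gammabound} is an equality at $s=m-1$ for all $\psi$ and all $\theta$. Hence $\df_m=0$.

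\emph{Step 3: the general case.} The zeros of $g_{j+1}/g_j$ are the $n_u>2j$ with $d(u)\leq j$. Its poles are the $n_u<2j$ with $d(k-1+pu)>j$. All are simple. Put $q=\lfloor j/p\rfloor$. Comparing heights shows that $n_u<2j$ is a pole if $2j-n_u<(p-1)q$, and is not one if $2j-n_u>(p-1)(q+1)$. If $j>0$ is one of the $c_u$, there are thus $j$ zeros and between $q-1$ and $q+1$ poles. Otherwise there are $j$ or $j+1$ zeros, and $q$ or $q+1$ poles. So $|\df_{j+1}-\df_j|\leq1$, and Step 2 gives $\df_m\leq\frac{p-1}2\leq p-3$.

Letting $\theta\to\frac1{p-1}$ in \eqref{gammabound}, the coefficient of $s^l$ in $\gamma_m$ has valuation at least $\frac{l(p-2)-(p-3)}{p-1}$. This valuation is an integer. So $\gamma_m$ is integral with constant reduction, and Step 1 shows that the constant is non-zero.
\end{proof}

\subsection{Gaussian elimination}
Define matrices of meromorphic functions on $|s|\leq1$ by
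\[
J=\begin{pmatrix}1&0\\L^{(m)}&1\end{pmatrix}\begin{pmatrix}A_m&0\\0&S^{(m)}\end{pmatrix}\begin{pmatrix}1&R^{(m)}\\0&1\end{pmatrix}.
\]
Their entries keep the indices of $J$. For $j<m\leq i$ we always write $t=i-j$. By the symmetry of $J$, there is a function $Q^{(m)}_{ij}$ with
\begin{equation}\label{Q}
R^{(m)}_{ji}=\frac{i!}{j!}\,Q^{(m)}_{ij},\qquad L^{(m)}_{ij}=(s-j)\cdots(s-i+1)\,Q^{(m)}_{ij}.
\end{equation}
Let $D_j=\det A_{j+1}/\det A_j$ be the pivots. Then
\begin{equation}\label{expand}
(A_m^{-1})_{ab}=\sum_{\max\{a,b\}\leq l<m}R^{(l)}_{al}D_l^{-1}L^{(l)}_{lb},\qquad S^{(m)}_{ab}=\sum_{m\leq l\leq\min\{a,b\}}L^{(l+1)}_{al}D_lR^{(l+1)}_{lb}.
\end{equation}
Here a factor with two equal lower indices means $-1$ in the first sum and $1$ in the second. By Proposition~\ref{minors}, up to a function of absolute value $1$ on $|s|\leq1$,
\begin{equation}\label{ratio}
\frac{D_m}{D_{m-1}}=\prod_{u\in\ZZ}\big(p(s-n_u)\big)^{[d(u)=m]+[d(k-1+pu)=m]-[c_u=m]-[c_u+1=m]}\qquad(m\geq1),
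\end{equation}
where a bracket is $1$ if its condition holds and $0$ otherwise.

\begin{lemma}\label{poles}
\begin{enumerate}
\item The matrices $A_m^{-1}$, $L^{(m)}$, $R^{(m)}$ and $S^{(m)}$ have at most simple poles, all at zeros of $g_m$. The poles $n_u$ of $Q^{(m)}_{ij}$ satisfy $j+m\leq n_u<i+m$. The rows $i\leq n_u-m$ of $S^{(m)}$ are regular at $n_u$.
\item If $n_u\geq2$, then $D_{c_u}(n_u)=-p^{c_u}$.
\item Let $n_u$ be a pole of $Q^{(m)}_{ij}$, with $p^e\mid u$ and $t<(p-1)p^{e+1}$. Put $\mu=\min\{m,n_u+1-m\}$ and $G=D_{c_u}A_\mu^{-1}$. If $i\leq n_u$, then
\[
p^e|\Res_{n_u}L^{(m)}_{ij}|\leq|G_{n_u-i,j}|_e,\qquad p^e|\Res_{n_u}R^{(m)}_{ji}|\leq|G_{j,n_u-i}|_e.
\]
If $i>n_u$, both left sides are less than $\max_a|G_{ja}|_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Proposition~\ref{minors} and its proof, the corank of $A_m(n_u)$ equals the order of $\det A_m$. So $A_m^{-1}$ has at most a simple pole. The kernel consists of the vectors of degree $<\mu$ killed by $\pr$. The left kernel consists of the functionals supported in degrees $<\mu$ that kill $\iota(V)$. The residue $\calR$ of $A_m^{-1}$ inverts the pairing between these kernels given by $J'(n_u)$. So $\calR$ is also the residue of $A_\mu^{-1}$, extended by zero. By \eqref{classical},
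\begin{equation}\label{res}
\Res L^{(m)}_{ij}=-p^{c_u}\calR_{n_u-i,j},\qquad\Res R^{(m)}_{ji}=-p^{c_u}\calR_{j,n_u-i}\qquad(i\leq n_u).
\end{equation}
For $i>n_u$ the residues are $0$ and $\sum_a\calR_{ja}J_{ai}(n_u)$. This gives (1), because a row of $S^{(m)}$ is regular when the same row of $L^{(m)}$ is.

(2) The vector $x=\bfe_{c_u}-R^{(c_u)}\bfe_{c_u}$ is regular at $n_u$ by (1). Both $Jx$ and $Wx$ vanish in degrees $<c_u$, hence so does $\iota(\pr x)$. Now $d(u)\leq c_u$, and the invertible matrix $A_{d(u)}(n_u)$ factors through $\iota$. So the first $d(u)$ coordinates are injective on $\iota(V)$. Thus $\pr x=0$ and $Jx=-Wx$. Compare the coefficients of $\bfe'_{c_u}$.

(3) By (1), \eqref{expand} and \eqref{ratio}, the poles of $(s-n_u)G_{ab}$ are among the $n_{u'}$ in $[a+b,n_u)$. If $a+b\geq n_u-t$, none of them lies in the disc $v_p(s-n_u)>e$. Then $|p^{c_u}\calR_{ab}|\leq p^{-e}|G_{ab}|_e$ by (2). Conclude by \eqref{res}, and by \eqref{integral} when $i>n_u$.
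\end{proof}

\section{Valuations of the pivots}\label{secgame}
In this section, we match the poles in \eqref{ratio} with zeros. The zeros that are left over produce the numbers $\delta_y$.

\begin{definition}[The chip game]
The game is played on the sites, in rounds $e=0,1,2,\dots$. The mirror $u$ is \emph{active} in round $e$ if $p^e\mid u$. Each round has two steps.
\begin{enumerate}
\item Deposit a chip on every site $z\equiv0\pmod{p^e}$. If $e\geq1$, also deposit a chip on every site $z\equiv k-1\pmod{p^e}$.
\item Each active mirror takes one chip from the nearest non-empty site $z^-$ on its left, and one from the nearest non-empty site $z^+$ on its right. We call $[z^-,z^+]$ its \emph{arc}.
\end{enumerate}
The chips taken are discarded, except that those taken by the mirror $0$ in rounds $e\geq1$ are \emph{frozen} in place. Frozen chips are ignored in step (2), but are counted everywhere else. A position is \emph{occupied} if some site with that position holds a chip.

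The \emph{span} of an arc is the set of degrees $[m,m')$, where $\{m,m'\}=\{d(z^-),d(z^+)\}$. Its \emph{interior positions} are the integers strictly between $m$ and $m'$. We only consider spans of mirrors $u\neq0$.
\end{definition}

After round $0$, the chips lie on the sites that flank no mirror. Call $u$ \emph{weak} if the positions $c_u$ and $c_u+1$ are unoccupied at that time. By \eqref{dfacts} these two conditions are equivalent. They imply that $c_u-1$ and $c_u+2$ are occupied, by the sites $x_u\mp\frac32$.

\begin{lemma}\label{game}
\begin{enumerate}
\item Apart from freezing, rounds $0,\dots,e$ are symmetric about each mirror active in round $e$. An arc of round $e$ ends, on each side, at or before the first multiple of $p^e$. These ranges are disjoint for distinct active mirrors, and avoid the sites $x_u\pm\frac12$, $x_u\pm\frac32$ of the other active mirrors $u$.
\item The sites flanking $u\neq0$ are empty after each round in which $u$ is active. One of them receives no chip in any later round.
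\item If a site holds a chip at some time after the deposit of round $e$, its position is not interior to a span of round $e$. The positions $0$ and $c$ are not interior to any span.
\item Let $0<m<c$ be unoccupied after round $e$ and occupied after a later round. Then $m\in\{c_u,c_u+1\}$ for a weak mirror $u$ active in round $e$, and $c_u-1$ is occupied after round $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $f\leq e$, the reflection in an active mirror exchanges the classes $0$ and $k-1$ modulo $p^f$, and permutes the mirrors active in round $f$. Between consecutive active mirrors lie $\frac{p+1}2\geq3$ multiples of $p^e$. This gives the other assertions.

(2) Let $z,z+1$ flank $u$, and let $e\geq1$. Then $u$ is active if and only if $2z+1\equiv k-1\pmod{p^e}$. In that case the two sites receive the same number of chips, at most one, and $u$ takes them at once. Otherwise they cannot both receive a chip. Finally, a site that receives no chip in one round receives none later.

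(3) The inside of an arc of round $e$ is empty after the deposit, and it stays empty. So the claim can fail only if the site and an end of the arc flank a second mirror. That mirror is inactive in round $e$ by (1), and this contradicts (2).

The arcs of $u$ lie between the sites $u$ and $k-1+pu$, which receive chips whenever $u$ is active. On this interval $n_z+1$ has constant sign. So the positions there are all $\geq0$ or all $\leq0$. The claim for $c$ follows from (1), as the mirror $0$ is always active.

(4) Let $z$ be a site of position $m$ that is non-empty later. It receives a chip in each of the rounds $0,\dots,e$, so it loses one in each. In particular it flanks a mirror $u$. Suppose that $f=v_p(u)<e$. The second multiple of $p^f$ on each side of $x_u$ keeps a chip in round $f$. These chips shield $z$ from all mirrors active in round $f+1$, a contradiction. So $u$ is active in round $e$. By (1), the sites $x_u\pm\frac32$ keep their chips through round $e$. As $m$ is unoccupied, their positions are $c_u-1$ and $c_u+2$.
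\end{proof}

Apart from $0$ and $k-1$, each site eventually holds a constant number of chips, its \emph{final} chips. The site $0$ is non-empty after every large round.

\begin{proposition}\label{deltachips}
For $1\leq y\leq c$, the number of final chips on the sites $y,\dots,c$ is $\delta_y$. The sites $c$ and $c+1$ each hold $\delta_c=v_p(c(c+1))$ final chips, and $\delta_{c-1}>\delta_c$.
\end{proposition}
\begin{proof}
The site $z$ receives $1+v_p(z)+v_p(k-1-z)$ chips. The mirror $u$ is active in $1+v_p(u)$ rounds. If each mirror $u<0$ took its chips from its flanking sites, allowing debts, the count on $y,\dots,c$ would therefore be $\delta'_y$. Each actual arc raises this count by one for $z^-<y<x_u$, and lowers it by one for $x_u+1<y\leq z^+$. So the partial sums of the true counts dominate those of the $\delta'_y$, with equality at every site that is not inside an arc. They form a concave function whose breaks are the non-empty sites. Equality holds at the breaks and at $0$ and $c$, so this function is the least concave majorant. The last assertions hold because no mirror $u\neq0$ reaches the sites $c-1$, $c$, $c+1$.
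\end{proof}

\subsection{Blocks}\label{blocks}
By Lemma~\ref{game}(3), a span either contains a span of an earlier round or is disjoint from it. A \emph{cut} of round $e$ is a position in $[0,c]$ that is not interior to a span of a round $\leq e$. The cuts divide $[0,c)$ into \emph{blocks}, each of which is a span or a single degree. For a block $b$ with midpoint $j$, put $D_b=D_j$. By Lemma~\ref{game}(1), if $u$ is active in round $e$ and $c_u\in b$, then $c_u$ is the midpoint of $b$.

Let $\pi_e(m)$ be the number of chips in position $m$ after round $e$, plus the number of sites $z\equiv k-1\pmod{p^{e+1}}$ in position $m$. Since $\nu_e(p(s-n_u))=1+\min\{e,v_p(u)\}$, formula \eqref{ratio} gives
\begin{equation}\label{slope}
\nu_e(D_{j'}/D_j)=\sum_{j<m\leq j'}\pi_e(m)+\tau_e(j')-\tau_e(j)\qquad(0\leq j<j'<c).
\end{equation}
Here $\tau_e(j)$ is the sum of $\sgn(c_u-j)$ over the arcs of rounds $\leq e$ whose span contains $j$. For $j'=c$, subtract $e$ from the right side. For $e=0$ the formula holds for all $j'>j$, with $\tau_0=0$.

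The function $\tau_e$ vanishes at the midpoint of each block and has sum zero on it. By Lemma~\ref{game}(3), $\pi_e$ and $\pi_{e-1}$ vanish at the interior positions of a block of round $e$. We record the consequences.
\begin{enumerate}
\item[(B1)] $|\prod_{j\in b}(D_j/D_b)|_e=1$ for each block $b$.
\item[(B2)] If $b'$ lies to the right of $b$, then $|D_{b'}|_e\leq|D_b|_e$. The inequality is strict if a position separating them is occupied after round $e$.
\item[(B3)] If $b'\subset b$ is a block of round $e-1$, then $|D_{b'}|_{e-1}=|D_b|_{e-1}$.
\item[(B4)] The sequence $\nu_0(D_j)$ is non-decreasing, and $|\nu_0(D_j/D_{c_u})|\geq\lfloor|j-c_u|/2\rfloor$. For $j<c_u$ we have $|D_{c_u}/D_j|_0<1$, unless $j=c_u-1$ and $u$ is weak.
\end{enumerate}
For (B4), note that each height other than the $c_u$ keeps one chip in round $0$, and that no two of the $c_u$ are consecutive.

\section{Estimates for the triangular factors}\label{secest}
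In this section, we bound $L^{(m)}$ and $R^{(m)}$, first for the Gauss norm of the unit disc and then on shrinking discs around $n$.

Call a pair $(i,j)$, and the entries $L_{ij}$, $R_{ji}$, $Q_{ij}$, \emph{exceptional} if $(i,j)=(c_u+1,c_u-1)$ with $u$ weak. If $m$ is occupied after round $0$, then $L^{(m)}$ has no exceptional entry. In particular $(i,j)$ and $(j,l)$ are never both exceptional.

\begin{lemma}\label{holpart}
If all residues of $Q=Q^{(m)}_{ij}$ have absolute value $\leq1$ (resp.\ $<1$), then $|Q|_0\leq1$ (resp.\ $<1$). If $p\mid m$ and $t\geq3$, then $|Q|_0<1$.
\end{lemma}
\begin{proof}
Write $z^b/b!=\sum_aC_{ab}\binom za$. Then $C_{ab}$ is the coefficient of $x^b$ in $(\exp(x)-1)^a$. So the $(a,b)$ entries of the unipotent matrices $C$ and $C^{-1}$ have valuation at least $-\lfloor\frac{b-a}{p-1}\rfloor$. Let $\tilde R$ be the analogue of $R^{(m)}$ for the matrix $P$. In block notation, $p^{-t/2}Q$ is the $(j,i)$ entry of $C_{11}^{-1}(C_{12}+\tilde RC_{22})$. Let $\frac1{p-1}<\theta<1$. On the circle $v_p(s)=\theta-1$, Cramer's rule and Lemma~\ref{halo} give $v_p(\gamma_m\tilde R_{ab})\geq-\theta(\lceil\frac{b-a}p\rceil+\df_m)$. Hence, on this circle,
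\[
v_p(\gamma_mp^{-t/2}Q)\geq-\max_{0\leq t'\leq t}\Big(\Big\lfloor\frac{t-t'}{p-1}\Big\rfloor+\theta\Big\lceil\frac{t'}p\Big\rceil\Big)-\theta\df_m.
\]
If $p\mid m$, letting $\theta\to1$ gives $\nu_0(Q)\geq\frac t2-\lceil\frac t{p-1}\rceil$, which is positive for $t\geq3$.

In general the right side is at least $-\lfloor\frac t{p-1}\rfloor-\theta(1+\df_m)$. For $\theta$ near $\frac1{p-1}$ this exceeds $-\lfloor\frac t{p-1}\rfloor-1$. The poles of $\gamma_mp^{-t/2}Q$ are among the $n_u$. Removing the principal parts leaves the non-negative part of its Laurent series on the circle. This part has coefficients in $\QQ_{p^2}$, so their valuations are at least $-\lfloor\frac t{p-1}\rfloor>-\frac t2$. The first claim follows, since $\gamma_m$ is a unit on $|s|\leq1$.
\end{proof}

\begin{proposition}\label{base}
For all $j<m\leq i$ we have $|Q^{(m)}_{ij}|_0\leq1$. The inequality is strict unless $(i,j)$ is exceptional.
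\end{proposition}
\begin{proof}
Note that $|R_{ji}|_0\leq|Q_{ij}|_0=|L_{ij}|_0$.

\emph{Step 1: $(i,j)=(c_u+1,c_u-1)$.} The only possible pole is $n_u$. By \eqref{res} and Lemma~\ref{poles}(2), the residue of $c_u(c_u+1)Q$ is that of $D_{c_u}/D_{c_u-1}$. Let $z$ be the site of position $c_u$ that flanks $u$. At $s=n_u$, it contributes to the numerator of \eqref{ratio} the valuation
\[
1+v_p(z-u)+v_p(k-1+pu-z)=1+v_p(c_u(c_u+1)).
\]
The denominator is $p(s-n_u)$. If $u$ is not weak, a second site contributes at least $1$. Now apply Lemma~\ref{holpart}.

\emph{Step 2: $p\mid m$.} Lemma~\ref{holpart} covers $t\geq3$. If $t\leq2$, then $Q$ has no pole outside the case of Step 1.

\emph{Step 3.} Let $\Xi$ be the lower unipotent matrix with $\Xi_{ij}=L^{(j+1)}_{ij}$. We prove the claim for its columns by induction on $j$. Let $m_0$ be the least multiple of $p$ greater than $j$.

If $j<i<m_0$, then $i!/j!$ is a unit and $t<p$. So it suffices to bound the residues of $R^{(j+1)}_{ji}$ by Lemma~\ref{poles}(3) with $e=0$. A pole $n_u$ has $c_u>j$ and $\mu=j+1$. Row $j$ of $G$ is $D_{c_u}/D_j$ times row $j$ of $\Xi^{-1}$, and the latter has norm $1$ by induction. By (B4), the residue has absolute value $<1$ unless $j=c_u-1$ and $u$ is weak. In that case row $j$ of $\Xi$ has no exceptional entry, so row $j$ of $\Xi^{-1}$ reduces to a standard basis vector. The residue can then be a unit only if $n_u-i=j$, which is the exceptional case.

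If $i\geq m_0$, use $\Xi_{ij}=\sum_{j\leq a<m_0}L^{(m_0)}_{ia}\Xi_{aj}$ and Step 2. Finally, $L^{(m)}=\Xi_{21}\Xi_{11}^{-1}$ for every $m$. In both products no new unit entries appear, because exceptional pairs cannot be composed.
\end{proof}

For a block $b=[m,m')$, let $X_b$ be the part of $S^{(m)}$ with both indices in $b$. Then $\det X_b=\prod_{j\in b}D_j$, and $X_b^{-1}$ is a corner of $A_{m'}^{-1}$. For each cut $\mu$ we have
\begin{equation}\label{LDU}
A_\mu=\bfL\cdot\diag(X_b)\cdot\bfR,
\end{equation}
with $\bfL$ and $\bfR$ block unipotent. Their entries outside the diagonal blocks are entries of $L^{(m)}$ and $R^{(m)}$ for cuts $m<\mu$.

\begin{theorem}\label{induction}
In each round $e\geq0$ the following hold.
\begin{enumerate}
\item For each block $b$, the matrix $X_b/D_b$ and its inverse have $|\cdot|_e$-norm $1$.
\item For each cut $m$ and $j<m\leq i<c$, we have $|L^{(m)}_{ij}|_e\leq1$ and $|R^{(m)}_{ji}|_e\leq1$.
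\item Both inequalities are strict if $(i,j)$ is not exceptional and $m$ is occupied after some round $\geq e$.
\end{enumerate}
\end{theorem}
\begin{proof}
In round $0$ the blocks are single degrees, and Proposition~\ref{base} applies. Let $e\geq1$, and let $\Omega$ be the disc $v_p(s-n)>e-1$. It contains $n_u$ exactly when $u$ is active in round $e$.

\emph{Proof of (1).} By induction and (B3), $|X_b/D_b|_{e-1}\leq1$. By (B1), it suffices to show that $X_b/D_b$ is regular at each $n_u\in\Omega$. If $c_u\in b=[m,m')$, then $m'=n_u+1-m$, and we use Lemma~\ref{poles}(1). Otherwise all the $D_j$ with $j\in b$ have the same order at $n_u$, since $d(u)$ and $d(k-1+pu)$ are not interior to $b$. If this order is $0$, then $A_m(n_u)$ is invertible. If it is $-1$, we use that $X_b$ has at most a simple pole. If it is $1$, then $D_bX_b^{-1}$ is regular at $n_u$ with non-zero determinant.

\emph{Proof of (2) and (3) for $t\geq p^e$.} Let $1\leq f\leq e$. By Lemma~\ref{poles}(1), $Q_{ij}$ has at most $\lceil t/((p-1)p^f)\rceil\leq\lfloor t/p^f\rfloor$ poles with $v_p(s-n)\geq f$. So $\nu_e(Q_{ij})\geq\nu_0(Q_{ij})-\sum_{f=1}^e\lfloor t/p^f\rfloor$. Both multipliers in \eqref{Q} have $\nu_e\geq\sum_{f=1}^e\lfloor t/p^f\rfloor$. Conclude by Proposition~\ref{base}.

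\emph{Proof of (2) and (3) for $t<p^e$.} We use induction on $m$. Let $F$ be one of the two entries. If $F$ has no pole in $\Omega$, then $|F|_e\leq|F|_{e-1}$. Otherwise it has exactly one pole $n_u$ there. Subtracting the principal part gives
\[
|F|_e\leq\max\{|F|_{e-1},\ p^e|\Res_{n_u}F|\}.
\]
So it suffices to bound the matrix $G=D_{c_u}A_\mu^{-1}$ of Lemma~\ref{poles}(3).

We have $u<0$ and $|n_u-2m|\leq t$, so $m<c-p^e$. Through round $e$, the arcs of the mirror $0$ involve only positions greater than $c-p^e$. By symmetry about $u$, it follows that $\mu$ is a cut, and that $\mu$ is occupied after round $e$ if $m$ is. Now \eqref{LDU}, part (1), (B2) and the induction on $m$ give $|G|_e\leq1$. They give $|G|_e<1$ if $m$ is occupied after round $e$.

Suppose that $m$ is occupied only later. The mirror given by Lemma~\ref{game}(4) must be $u$, since $|n_u-2m|<p^e$. So $u$ is weak, $\mu=c_u$, and $c_u-1$ is occupied after rounds $0$ and $e$. By (B2) and by (3) for the cut $c_u-1$, every entry of $G$ other than $G_{c_u-1,c_u-1}$ has norm $<1$. That entry corresponds to the exceptional pair.
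\end{proof}

\section{The derivative of $J$ at weight $k$}\label{secder}
In this section, $V$, $\calP$ and $W$ are taken at $s=n$. Put $Z=\ker(\pr)\subset\calP$ and $\hat W=p^{-c}W$. We describe the operator
\[
B=-p^{-c}\Big(J'(n)+\frac{h_k}2J(n)\Big)
\]
on $Z$, modulo $\iota(V)$. It is convenient to work with $\calJ=J/D_c$. By \eqref{classical} and Lemma~\ref{poles}(2), $\calJ(n)-\hat W=-p^{-c}\iota\circ\pr$ on $\calP$.

\begin{lemma}\label{harmonic}
The operator $B-\calJ'(n)$ has norm at most $p^{\delta_c}$ on $Z$.
\end{lemma}
\begin{proof}
On $Z$ it equals $\big(\frac{D_c'}{D_c}(n)+\frac{h_k}2\big)\hat W$. The set $\Lambda$ of sites $z>0$ with $d(z)\leq c$ consists of $1,\dots,c-1$ and one of $c,c+1$. The zeros of $D_c$ are the $n_z$ with $z\in\Lambda$. By \eqref{dfacts}, its poles are the $n_{-z/p}$ with $z\in\Lambda$ and $p\mid z$. So, modulo $\calO$,
\[
\frac{D_c'}{D_c}(n)\equiv-\frac1{p-1}\Big(\sum_{z\in\Lambda}\frac1z+\sum_{z\in\Lambda,\ p\mid z}\frac pz\Big)\equiv-\frac{p+1}{p-1}\sum_{z\in\Lambda}\frac1z.
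\]
This is congruent to $-h_k/2$ modulo $\frac1{c(c+1)}\calO$.
\end{proof}

\begin{lemma}\label{laurent}
Put $G=D_cA_c^{-1}$, and expand the entries of $G$, $L^{(c)}$, $R^{(c)}$ and $S^{(c)}/D_c$ in powers of $x=s-n$. The coefficients of $x^0$ and $x^1$ are integral. For the first three matrices, the coefficient of $x^0$ reduces to zero, except possibly for $G_{c-1,c-1}$, $L^{(c)}_{c+1,c-1}$ and $R^{(c)}_{c-1,c+1}$ when the mirror $0$ is weak.
\end{lemma}
\begin{proof}
Let $F$ be an entry of $L^{(c)}$ or $R^{(c)}$, or one term of \eqref{expand} for $G$ or $S^{(c)}/D_c$. By Proposition~\ref{base} and (B4), $|F|_0\leq1$. For the first three matrices the inequality is strict outside the listed exceptions. This suffices if $F$ has no pole with $0<|x|<1$.

Otherwise, suppose first that $F$ is a term of \eqref{expand}. Put $t_1=|a-l|$, $t_2=|b-l|$, $t_3=2|l-c|$, and $q_i=\lfloor\frac{t_i+t_3}{p(p-1)}\rfloor$ for $i=1,2$. By Lemma~\ref{poles}(1) and \eqref{ratio}, for suitable signs the function
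\[
\tilde F=xF\prod_{i=1}^2\prod_{w=1}^{q_i}\big(x\pm p(p-1)w\big)
\]
has no pole in $|x|<1$. By \eqref{Q}, Proposition~\ref{base} and (B4),
\[
\nu_1(\tilde F)\geq\lfloor t_1/p\rfloor+\lfloor t_2/p\rfloor+\lfloor t_3/4\rfloor\geq(p-1)q-1,\qquad q=\max\{q_1,q_2\}\geq1.
\]
If $p=5$ and $q_1=q_2=1$, then even $\nu_1(\tilde F)\geq4$, because $t_2\geq5$ or $t_3\geq16$. For an entry of $L^{(c)}$ or $R^{(c)}$, let $q_1$ and $q_2$ count its possible poles in $0<|x|<1$ on the two sides of $n$. Then $\nu_1(\tilde F)\geq\lfloor t/p\rfloor\geq(p-1)(q_1+q_2)$.

Put $e=1+\lfloor\log_pq\rfloor$. Cauchy's estimate on $v_p(x)>e$ shows that the coefficient of $x^\ell$ in $F$ has valuation at least
\[
\nu_1(\tilde F)-v_p\big((pq_1)!\,(pq_2)!\big)-(\ell+1)e.
\]
For $\ell=1$, we subtract $q_1+q_2+2$ if $q<p$, and at most $\frac52q+2+2\log_5q$ if $q\geq p$. In every case the result is non-negative. So it is positive for $\ell=0$.
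\end{proof}

We now sum over all $\psi$ and write $d_\psi$ for the position function. Fix $y$ with $0\leq y<c$, and a scalar $\lambda$ with $\delta_{y+1}<-v_p(\lambda)<\delta_y$. Consider the graph
\[
\calG=\{(v,v')\in Z\times\calI':\ \lambda v'-Bv\in\iota(V)\},
\]
which has the same dimension as $\calP$. Let $E_0\subset\bar\calP'$ be spanned by the vectors $\bfe'_j$ with $j<d_\psi(y)$, for all $\psi$. Let $F_0\subset\bar\calP$ be spanned by the $\bfe_j$ with $d_\psi(y)\leq j\leq n$.

\begin{proposition}\label{graph}
We have $\bar\calG=F\times E$, where $E$ lies in degrees $<c$ and $F\subset\bar\calP$ contains the degrees $c,\dots,n$. Moreover, one of the following holds, with $j=\hgt(y)$.
\begin{enumerate}
\item $F=F_0$, and $E$ is obtained from $E_0$ by adding vectors of degree $j+1$ to the basis vectors of degree $j-1$.
\item $E=E_0$, and $F$ is obtained from $F_0$ by adding vectors of degree $j-1$ to the basis vectors of degree $j+1$.
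\end{enumerate}
\end{proposition}
\begin{proof}
Fix $\psi$ and put $m=d(y)$. By Proposition~\ref{deltachips}, $m$ is occupied after all large rounds. By Lemma~\ref{harmonic} we may replace $B$ by $\calJ'(n)$. If $v(s)\in\calP$ is regular at $n$, then
\begin{equation}\label{diff}
\calJ'(n)v(n)\equiv\frac{d}{ds}\Big|_{s=n}(\calJ-\hat W)v(s)\pmod{\iota(V)}.
\end{equation}

\emph{Degrees $\geq c$.} For $c\leq a\leq n$, put $v_a=\bfe_a-R^{(c)}\bfe_a+G\bfe'_{n-a}$, omitting the last term if $a=c$. It is regular at $n$ by \eqref{res}. The vector $(\calJ-\hat W)v_a$ vanishes in degrees $<c$. So $v_a(n)\in Z$, as in the proof of Lemma~\ref{poles}(2). Its other coordinates are signed sums of constants and entries of the four matrices of Lemma~\ref{laurent}. By \eqref{diff} and $|\lambda|>1$, we get $(\overline{v_a(n)},0)\in\bar\calG$.

\emph{Degrees $<c$.} Put $\calR=\Res_nG$, which maps into $Z$. For $w$ supported in degrees $<c$, apply \eqref{diff} to $(s-n)Gw$. This gives
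\begin{equation}\label{BR}
\calJ'(n)\calR w\equiv\tilde Lw\pmod{\iota(V)},\qquad \tilde L=\big(1+L^{(c)}-\hat WG\big)(n),
\end{equation}
and $\tilde L$ is integral by Lemma~\ref{laurent}.

Take a round $e$ so large that the blocks have stabilized, and that the disc $v_p(s-n)\geq e$ contains no zero of $g_1,\dots,g_{c+1}$ other than $n$. Evaluate \eqref{LDU} for $\mu=c$ at $s=n$. By Lemma~\ref{poles}(1) and Theorem~\ref{induction}, $\bfL$ and $\bfR$ are regular and integral there, and
\[
\calR=\bfR^{-1}\diag(\calR_b)\bfL^{-1},\qquad\calR_b=\Res_n(D_c/D_b)\cdot(\text{an isometry}).
\]
For blocks to the left of $d(0)$ we have $\calR_b=0$. For any other block $b=[m_1,m_2)$, formula \eqref{slope} shows that the valuation of $\Res_n(D_c/D_b)$ is the number of final chips in the positions $m_2,\dots,c$. By Lemma~\ref{game}(2), $d$ is non-decreasing on the sites $z<c$ that hold final chips. So by Proposition~\ref{deltachips}, this valuation is $\geq\delta_y$ if $b$ lies to the left of $m$, and $\leq\delta_{y+1}$ otherwise. By \eqref{BR}, $\bar\calG$ contains the reductions of
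\[
(0,\tilde L\bfL\bfe'_a)\quad(a<m),\qquad(\bfR^{-1}\bfe_a,0)\quad(m\leq a<c).
\]
Together with the $(\overline{v_a(n)},0)$, these are $n+1$ independent vectors. So they span the $\psi$-part of $\bar\calG$.

\emph{The shape of $E$ and $F$.} The $\bfL\bfe'_a$ with $a<m$ span the graph of $L^{(m)}(n)$, restricted to degrees $<c$. The $\bfR^{-1}\bfe_a$ with $a\geq m$ span the graph of $-R^{(m)}(n)$. By Theorem~\ref{induction}(3), only exceptional entries survive reduction. If the mirror $0$ is not weak, then $\tilde L$ reduces to the inclusion and $v_a(n)$ reduces to $\bfe_a$. If it is weak, then $m\leq c-1$, and no exceptional entry has first index $c-1$. So $E$ has no component in degree $c-1$, and $F$ contains $\bfe_{c-1}$. Thus the exceptions in Lemma~\ref{laurent} have no effect.

An exceptional entry at the cut $m$ can occur only if $y$ flanks a mirror $u\neq0$. Then $j=c_u$, and the pair is $(j+1,j-1)$. Put $f=v_p(u)$. The corresponding $Q$ has at most a simple pole at $n_u$ and no other pole, so $|Q(n)|\leq p^f$. By Lemma~\ref{game}(2), $y$ is congruent to $0$ or $k-1$ modulo $p^{f+1}$. Recall that $y\in\{j+u,j+u+1\}$ and $n=2j-(p-1)u$. If $y\equiv k-1$, then $p^{f+1}\mid j(j+1)$, so the entry of $R^{(m)}(n)$ reduces to zero by \eqref{Q}. If $y\equiv0$, then $p^{f+1}\mid(n-j)(n-j+1)$, so the entry of $L^{(m)}(n)$ reduces to zero. These conditions do not depend on $\psi$, and they give (1) and (2) respectively.
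\end{proof}

\section{Slopes of $\calL$-invariants}\label{secglobal}
In this section, we pass from $J$ to $U_p$ and prove the results of the introduction. We use two known theorems.

\begin{theorem}[{Greenberg--Stevens formula; \cite{Co}, \cite[Proposition 2.6]{Be}, \cite[\S3]{ABGT}}]\label{GS}
To each $p$-newform $f$ of sign $\e$ in $S_k(\Gamma_0(Np))_{\bar r}$ is attached an analytic function $a_f$ near $k$, with $a_f(k)=\e p^c$ and $\calL_f=-2a_f'(k)/a_f(k)$. For $u>0$ sufficiently divisible by $p$, the $a_f(k_u)$ are the eigenvalues of $U_p$ on $S_{k_u}(\Gamma_0(Np))_{\bar r}$ close to $\e p^c$.
\end{theorem}

\begin{theorem}[{Deligne, Fontaine; \cite[Theorems 2.5 and 2.6]{Ed}}]\label{DF}
Let $g$ be a mod $p$ cuspidal eigenform of level prime to $p$ and weight $a+2$, with $0\leq a\leq p-1$. The semisimplified restriction to $I_{\QQ_p}$ of its Galois representation is $\omega^{a+1}\oplus1$ if $a_p(g)\neq0$, and $\omega_2^{a+1}\oplus\omega_2^{p(a+1)}$ if $a_p(g)=0$.
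\end{theorem}

\subsection{An exact functor}\label{functor}
Assume for now that $N>1$. Let $\Gamma=\Gamma_0(N)$, and let $\Delta$ be the group of divisors of degree zero on the orbit $\Gamma\infty$. As $\Gamma$ has a second cusp, $\Gamma/\{\pm1\}$ is the free product of the stabilizer of $\infty$ and cyclic groups of orders $2$, $3$ or $\infty$. So $\Delta$ is the direct sum of the modules induced from the augmentation ideals of these cyclic groups. Thus $\ZZ_p\otimes\Delta$ is a finitely generated projective $\ZZ_p[\Gamma]$-module.

It follows that the functor $\Hom_\Gamma(\Delta,-)$ on continuous $K$-modules is represented by a finitely generated projective $\calO[\![K]\!]$-module. The Hecke operators away from $2Np$ act on it. Let $M$ be the direct summand belonging to $\bar r$. Then $M(Y)=\gothe Y^{\oplus\ell}$ for an idempotent matrix $\gothe$ over $\calO[\![K]\!]$. In particular $M$ is exact and commutes with reduction.

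The cohomology sequence of $0\to\Delta\to\ZZ[\Gamma\infty]\to\ZZ\to0$ and the Eichler--Shimura isomorphism describe the classical spaces. Namely, $M(V_{n_u})$ consists of two copies of $S_{k_u}(\Gamma_0(N))_{\bar r}$ and an Eisenstein part. The same holds for $M(\calP)$ at level $Np$. The Eisenstein eigenvalues of $T_p$ have the form $\zeta+\zeta'p^{n_u+1}$, with roots of unity $\zeta,\zeta'$. The dimension of the Eisenstein part is independent of $u\geq0$, so
\begin{equation}\label{dims}
\dim M(V_{n_y})-\dim M(V)=2\big(d_{\bar r}(y)-d_{\bar r}(0)\big).
\end{equation}

An Atkin--Lehner matrix in $\Pi\cdot\Iw$ defines an isometry $\phi:M(\calI')\to M(\calI)$, and $U_p=\phi J$. The map $\phi$ is analytic in $s$ for $|s|\leq1$, and its reduction preserves degrees. We extend $\phi$ by zero on the kernel of $\gothe$, so that $U_p(s)$ acts on a fixed Banach space.

At $s=n$, the map $w=\phi\hat W$ is an isometric involution of $M(\calP)$. Its reduction sends degree $j$ to degree $n-j$. Put $O=\phi\iota M(V)$ and $\calN_\e=\{v\in M(Z):wv=-\e v\}$. By Deligne's bound and the shape of the Eisenstein eigenvalues, $\pm(p+1)p^c$ is not an eigenvalue of $T_p$ on $M(V)$. So we have the usual decomposition into old and new parts,
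\begin{equation}\label{oldnew}
M(\calP)=O\oplus wO\oplus\calN_+\oplus\calN_-.
\end{equation}
Here $U_p$ acts on $\calN_\e$ by $\e p^c$, and it has no such eigenvalue on $O\oplus wO$.

By \eqref{integral}, for $u\geq0$ every eigenvalue of $U_p(n_u)$ of slope $c$ occurs in $M(\calP)$. Let $\rho$ be the spectral projector of $U_p(n)$ onto $\calN_\e$. First-order perturbation theory and Theorem~\ref{GS} show that the operator
\begin{equation}\label{Theta}
\Theta=-p^{-c}\rho\Big(U_p'(n)+\frac{h_k}2U_p(n)\Big)=\rho(\phi B+\eta)\qquad\text{on }\calN_\e
\end{equation}
has the eigenvalues $\frac\e2(\calL_f-h_k)$, each twice. Here $\eta=\gothe\phi'(n)\hat W$ has norm at most $1$.

\begin{lemma}\label{transversal}
Keep the notation of Proposition~\ref{graph}. The spaces $E$ and $F$ are $K$-stable, and
\[
\calG_M=\{(v,v')\in M(Z)\times M(\calI'):\ \lambda v'-\gothe Bv\in\iota M(V)\}
\]
has reduction $M(F)\times M(E)$. We have $\dim M(E)=\dim M(V_{n_y})$. If \eqref{hyp} holds, then $M(\bar\calP)=\bar\phi M(E)\oplus M(F)$.
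\end{lemma}
\begin{proof}
Let $g$ be a matrix over $\calO[\![K]\!]$, and differentiate $J(s)g(s)=g(s)J(s)$. The derivative of $g(s)$ has norm $\leq1$. By \eqref{classical} and \eqref{integral}, $J(n)$ has norm $\leq p^{-c}$ on $Z$, and also on all of $\calI$ modulo $\iota(V)$. So $Bg-gB$ has norm $\leq1$ on $Z$ modulo $\iota(V)$. As $|\lambda|>1$, the space $\bar\calG$ is $K$-stable, and $\bar\calG_M\supset M(F)\times M(E)$. The same inclusion holds for $1-\gothe$, so counting dimensions gives equality.

The spaces $E_0$ and $F_0$ are associated graded spaces of $E$ and $F$, hence also $K$-stable. Write $n_y=(p+1)j+a$ with $0\leq a\leq p-1$, and put $\sigma=\Sym^a\otimes\det^j$. The space $E_0$ consists of all degrees $<j$ and a subrepresentation of dimension $a+1$ in degree $j$. The degree $j$ part of $\bar\calI'$ is the principal series of homogeneous functions of degree $a$ on $\FF_p^2\setminus\{0\}$, twisted by $\det^j$. Its only subrepresentation of dimension $a+1$ is $\sigma$. Likewise $\bar\calP/F_0$ consists of all degrees $<j$ and the quotient $\sigma$ in degree $j$. The filtration of $\bar V_{n_y}$ by powers of $X^pY-XY^p$ has the same graded pieces as $E_0$ (see \cite{Gl}). This gives the dimension of $M(E)$.

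In both cases of Proposition~\ref{graph}, the map $\bar\phi:M(E)\to M(\bar\calP/F)$ is therefore triangular. It is bijective in degrees $<j$, and in degree $j$ it is an endomorphism of $M(\sigma)$. After untwisting by $\det^j$, this endomorphism is a non-zero multiple of $T_p=\pr\circ\phi\circ\iota$ modulo $p$, in weight $a+2$ and localized at $\bar r\otimes\omega^{-j}$. Indeed, modulo $p$ the matrix $\Pi$ kills every monomial except $X^a$.

Suppose that this endomorphism is not invertible. By projectivity there is an eigenclass in characteristic zero whose $T_p$-eigenvalue is not a unit, and it must be cuspidal. By Theorem~\ref{DF}, $\bar r|_{I_{\QQ_p}}$ is the sum of $\omega_2^{a+1+(p+1)j}=\omega_2^{k_y-1}$ and its conjugate. This contradicts \eqref{hyp}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $N>1$, and take $\lambda$ with $\delta_{y+1}<-v_p(\lambda)<\delta_y$. By \eqref{integral}, $M(\calP)$ has an orthogonal complement $C$ in $M(\calI)$ on which $U_p(n)$ has norm $<p^{-c}$. Then $(U_p(n)-\e p^c)C$ is also an orthogonal complement, and it lies in $\ker\rho$. Let $\tau:M(\calI)\to M(\calP)$ be the projection along it. For a variable $T$, define
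\[
\Psi_T:\calG_M\to M(\calP),\qquad(v,v')\mapsto(1+\e w)v+(1-\e w)\tau\big(\phi v'+\lambda^{-1}\eta v-Tv\big).
\]
This is an integral map between spaces of the same dimension.

Filter the source by $\{v=0\}\subset\{v\in\calN_\e\}$, and the target by $(1-\e w)O\subset(1-\e w)M(\calP)$. By \eqref{oldnew}, $\Psi_T$ induces isomorphisms independent of $T$ on the bottom and top graded pieces. By \eqref{Theta}, it induces $2(\lambda^{-1}\Theta-T)$ on the middle piece $\calN_\e$. So $\det\Psi_T$ is a non-zero multiple of the characteristic polynomial of $\lambda^{-1}\Theta$.

The reduction of $\Psi_T$ is the map
\[
M(F)\times M(E)\to M(\bar\calP),\qquad(v,v')\mapsto(1+\e\bar w)v+(1-\e\bar w)(\bar\phi v'-Tv).
\]
Let $F_1$ be the part of $M(F)$ in degrees $<c$, and let $H$ be the $(-\e)$-eigenspace of $\bar w$ in degree $c$. Since $M(F)$ contains all degrees $\geq c$, the map $1+\e\bar w$ sends it onto the $\e$-eigenspace of $\bar w$, with kernel $(1-\e\bar w)F_1\oplus H$. By Lemma~\ref{transversal}, $\bar\phi M(E)\oplus F_1$ is the whole part of degree $<c$. Hence the reduced determinant is a non-zero multiple of $T^\kappa$, where
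\[
\kappa=\dim F_1+\dim H=\dim M(F)-\dim(1+\e w)M(\calP).
\]
So $\Theta$ has exactly $\kappa$ eigenvalues of absolute value less than $|\lambda|$, and none of absolute value $|\lambda|$. By \eqref{oldnew}, $\dim\calN_\e=\dim M(Z)-\dim(1+\e w)M(\calP)$. The number of larger eigenvalues is therefore
\[
\dim M(Z)-\dim M(F)=\dim M(E)-\dim M(V)=2\big(d_{\bar r}(y)-d_{\bar r}(0)\big),
\]
by \eqref{dims}. As $-v_p(\lambda)$ may be any rational number in $(\delta_{y+1},\delta_y)$, the theorem follows for $N>1$.

For $N=1$, run the same argument with the functor of invariants under the unit group of the Hurwitz quaternions. This group has order $24$, so the functor is again represented by a projective module. By the Jacquet--Langlands correspondence, its classical spaces contain each form of tame level $2$ that is new at $2$ exactly once. They contain nothing else, except for the constants in weight $2$, on which $T_p$ is a unit. So the theorem holds for the forms that are new at $2$. Subtracting this from the theorem for $N=2$ leaves two copies of the theorem for $N=1$.\qed

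\subsection{Proof of Corollary~\ref{reducible}}
Part (1) is Theorem~\ref{main} for $y_1$ and $y_2$. The case $y=c-1$ shows that the other forms satisfy $v_p(\calL_f-h_k)\geq-\delta_c$. Their number is at most $\dim F_1+\dim H$, computed at level $2$ if $N=1$. Since $n_{c-1}=(p+1)(c-1)+2$, this is at most the sum of $\dim M(\sigma)$ over
\[
\sigma=\Sym^{p-3}\otimes{\det}^{c+1},\qquad{\det}^c,\qquad\Sym^{p-1}\otimes{\det}^c.
\]
The sum is bounded independently of $k$. If it is non-zero, then $(\bar r|_{I_{\QQ_p}})^{\mathrm{ss}}\simeq\omega^{c+1}\oplus\omega^c$, by Theorem~\ref{DF} for cuspidal classes and directly for Eisenstein classes. This proves (2). Part (3) follows from the ultrametric inequality.\qed

\subsection{Proof of Corollary~\ref{equi}}
Legendre's formula applied to \eqref{deltaprime} gives $\delta'_y=\frac{p-1}{p+1}(c-y)+O(\log k)$. On each segment of the concave majorant, the slope lies between the first and the last $\delta'_y$. As the main term is decreasing, $\delta_y$ satisfies the same estimate. So any $\ell$ consecutive sites in $[1,c]$ hold $\frac{p-1}{p+1}\ell+O(\log k)$ final chips.

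Condition \eqref{hyp} fails for at most two classes of $y$ modulo $p+1$. A site $z$ holds at most $1+v_p(z)+v_p(k-1-z)$ chips, so these classes account for at most $\frac2{p-1}\ell+O(\log k)$ of the chips. Since $\frac2{p-1}<\frac{p-1}{p+1}$, the values of $y$ to which Theorem~\ref{main} applies have gaps $O(\log k)$.

The degree $j$ part of $\bar\calI'$ depends only on $j$ modulo $p-1$. So the filtration in Lemma~\ref{transversal} gives $d_{\bar r}(y)-d_{\bar r}(0)=\beta y+O(1)$ for a constant $\beta$, which is positive by assumption. The formula for $\dim\calN_\e$ shows that there are $\beta c+O(1)$ forms of sign $\e$. Hence, uniformly for $0\leq x\leq1$, the proportion of forms with $v_p(\calL_f-h_k)\leq-\frac{p-1}{p+1}cx$ is $1-x+O(\log k/k)$. As $v_p(h_k)\geq-\log_pk$, the same holds for $v_p(\calL_f)$.\qed

\end{document}
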